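\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Drinfeld Cusp Forms at Infinite Level]{Hecke Eigenspaces of Drinfeld Cusp Forms at Infinite Level}
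\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we determine, for odd $q$, the Hecke eigenspace of a $T$-new Drinfeld cusp form in the whole tower $\Gamma(\n T^n)$, $n\ge1$, as a representation of $\SL_2(\F_q((T)))$. The weight and the tame level $\n$ are arbitrary. We assume that all forms for $\Gamma_1(\n T)$ with the given eigenvalues are new, and we show that this is automatic for $\n=1$. The eigenspace is a specialization of the Steinberg module of the affine Lie algebra $\widehat{\mathfrak{sl}}_2$. It depends only on the $\cL$-invariants at $T$, and it determines them. We also identify the weight two cusp forms of $T$-power level with the dual Steinberg module, and prove that the $T$-adic Hecke algebra of tame level one is an Iwasawa algebra.
\end{abstract}

\maketitle

\section{Introduction}

A classical newform is determined by its Hecke eigenvalues. More is true. The cusp forms of all levels $Np^n$ with these eigenvalues make up copies of one irreducible representation of $\GL_2(\mathbb Q_p)$, and the local Langlands correspondence says which one. With coefficients of characteristic $p$ the eigenspaces are harder to describe. For modular curves, Emerton \cite{Eme11} showed that they are governed by the mod $p$ Langlands correspondence for $\GL_2(\mathbb Q_p)$. For other local fields, two central questions are whether an eigenspace depends only on local data, and how to construct it from those data (cf. \cite{BHH26}).

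Drinfeld cusp forms take values in characteristic $p$, so the same questions arise for them. B\"ockle \cite{Boc02} attached a Galois character to each eigenform. Li and Meemark \cite{LM08} described the eigenspaces of the degree one Hecke operators for $\Gamma_1(T)$ and $\Gamma(T)$ in weights $k\le q$, and found that diagonalizability already fails for $\Gamma(T)$. Bandini and Valentino \cite{BV22} developed a notion of newform. Hattori computed the Hecke action on the ordinary forms for $\Gamma_1(T^n)$ in \cite{Hat22}, and the growth of the generalized eigenspaces of finite slope along $\Gamma_1$-towers in \cite{Hat26}. Nicole and Rosso \cite{NR21} constructed the modular curve of infinite level and asked for an $R=\mathbb T$ theorem. To our knowledge, no eigenspace has been determined in a full tower of principal congruence subgroups, and no candidate for one has been proposed.

Our aim is to answer both questions for newforms at a place of degree one. Let $q$ be odd, $K_T=\F_q((T))$ and $G=\SL_2(K_T)$. The answer comes from the affine Lie algebra $\widehat{\mathfrak{sl}}_2$. Its integrable module of highest weight $(p-1)\rho$ has level $2p-2$, which is the critical level modulo $p$. The tensor product $V$ of the Frobenius twists of its reduction is a smooth representation of $G$, free over a polynomial ring $Z$ of Sugawara operators. We show that the points of $Z$ are exactly the possible $\cL$-invariants, that is, the linear forms $\cL$ on $\Hom(K_T^\times,\F_q)$ with $\cL(\ord)=1$ (Theorem \ref{gen}). Such an $\cL$ plays the part of a Tate period modulo $p$th powers. The fibers $\pi(\cL)$ of $V$ are thus a purely local family of representations.

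Now let $k\ge 2$, let $\n$ be prime to $T$, and let $\chi$ be a system of Hecke eigenvalues whose eigenforms for $\Gamma_1(\n T)$ are all $T$-new. Our main result, Theorem \ref{main}, is the isomorphism
\[
\bigcup_{n\ge1} S_k(\Gamma(\n T^n))[\chi]\;\cong\; V\otimes_Z S_k(\Gamma(\n)\cap\Gamma_1(T))[\chi],
\]
where $Z$ acts on the finite-dimensional space on the right through the $\cL$-invariants. In particular, a newform of multiplicity one has eigenspace $\pi(\cL)$, whatever its weight and tame level. For $\n=1$ the hypothesis holds for every newform of every weight. In that tower we also prove that the weight two forms are the dual of $V$, and that the completed Hecke algebra is both the completion of $Z$ and an Iwasawa algebra (Theorem \ref{RT}). We do not treat $p=2$, places of higher degree, or the eigenspaces of forms that are old at $T$.

The module of highest weight $(p-1)\rho$ was studied by Mathieu \cite{Mat96}, who found the character of its simple quotient; see also Arakawa and Wang \cite{AW16}. The use of Sugawara operators, of the Miura transformation and of coordinate changes is modeled on the work of Feigin and Frenkel in characteristic zero \cite{Fre07}. The link with cusp forms and with $\cL$-invariants appears to be new.

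Sections 2 and 3 concern harmonic cocycles and Hecke operators, and Section 4 concerns newforms. The local theory occupies Sections 5 and 6. The main theorem is proved in Section 7, by moving the tame level and the weight towards $\infty$ in a one-parameter family. Section 8 treats tame level one, and the last section returns to the eigenforms of Li and Meemark.

\section{Drinfeld Cusp Forms and Harmonic Cocycles}

Throughout, $\F$ is a field with $q=p^\nu$ elements, $p$ is odd, and $A=\F[T]$. Put $K_\infty=\F((1/T))$, $K_T=\F((T))$ and $\cO=\F[[T]]$. Let $C$ be the completed algebraic closure of $K_\infty$. When $T$ is used as a scalar in $C$ we call it $\theta$. The group $\Delta=\SL_2(\F[T,T^{-1}])$ is dense in $G=\SL_2(K_T)$ and in $\SL_2(K_\infty)$. These two groups are exchanged by the anti-involution $g^\dagger(T)={}^tg(1/T)$. Write
\[
x(b)=\mat1b01,\quad y(b)=\mat10b1,\quad \langle a\rangle=\diag(a,a^{-1}),\quad \tau=\langle T\rangle,\quad N_0=x(\cO).
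\]
Let $G_0$ and $G_1$ be the stabilizers in $G$ of $\cO\oplus\cO$ and $T^{-1}\cO\oplus\cO$. Let $B=G_0\cap G_1$, and let $I$ be the pro-$p$ Sylow subgroup of $B$. Then $\Gamma_1(T)=\Delta\cap I$.

Let $\epsilon_0$ be a directed edge fixed by $B^\dagger$ in the tree of $\SL_2(K_\infty)$, and put $\epsilon_j=\diag(T^j,1)\epsilon_0$. The path formed by the $\epsilon_j$ is a fundamental domain for $\Gamma_1(T)$. All stabilizers are finite, and that of $\epsilon_0$ is trivial. The edge $\epsilon_j$ is fixed by $x(\F)$ if $j>0$ and by $y(\F T)$ if $j<0$. The $\Gamma_1(T)$-translates of $\pm\epsilon_0$ are called \emph{stable}.

For an $\F[\Delta]$-module $W$, let $H(W)$ be the space of all $W$-valued harmonic cocycles. These are the alternating functions on directed edges whose sum at each vertex is zero; no invariance is imposed. The action is $(g\bc)(\epsilon)=g\,\bc(g^{-1}\epsilon)$. On
\[
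\cS(W)=\bigcup_{n\ge1}H(W)^{\Gamma(T^n)}
\]
it extends uniquely to a smooth action of $G$. A harmonic cocycle vanishing on the stable edges is zero, since its value at any edge is the sum of its values at the sources of that edge \cite{Tei91}. Let $\eta$ be the harmonic cocycle supported on the fundamental domain with $\eta(\epsilon_j)=1$.

\begin{lem}\label{free}
Every $\bc\in H(W)$ satisfies
\begin{equation}\label{poincare}
\bc(\epsilon)=\sum_{\gamma\in\Gamma_1(T)}\eta(\gamma\epsilon)\,\bc(\gamma^{-1}\epsilon_0).
\end{equation}
The map $\bc\mapsto(g\mapsto(g\bc)(\epsilon_0))$ identifies $\cS(W)$ with the space $C^\infty(I,W)$ of locally constant functions, on which $I$ acts by right translation.
\end{lem}

\begin{proof}
The sum is finite. For arbitrary values $\bc(\gamma^{-1}\epsilon_0)$ it defines a harmonic cocycle with these values. This proves (\ref{poincare}) and identifies $H(W)$ with all maps $\Gamma_1(T)\to W$. Now take invariants under $\Gamma(T^n)$.
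\end{proof}

Hence $\cS$ is exact, it commutes with extension of scalars, and $\cS(W)$ is injective as a smooth representation of $I$.

Let $W_k$ be the dual of the space of binary forms of degree $k-2$ over $C$, with the action $(gw)(P)=w(P\circ g(\theta))$. By Teitelbaum's theorem \cite{Tei91}, the residue map identifies the space $S_k(\Gamma)$ of Drinfeld cusp forms with $H(W_k)^\Gamma$, for every congruence subgroup $\Gamma$ of $\SL_2(A)$.

Fix $\n\in A$ prime to $T$. Let $\mathcal G\subset\GL_2(\F(T))$ be the group of matrices that are integral at $\n$ and have determinant $1$ modulo $\n$. Let $W_{k,\n}$ be the tensor product of $W_k$ with the functions on $\SL_2(A/\n)$, where $\mathcal G$ acts on the second factor by right translation. Evaluation at the identity gives
\[
\cS_k(\n):=\cS(W_{k,\n})=\bigcup_{n\ge1}S_k(\Gamma(\n T^n)).
\]
Left translation gives a commuting action of $\SL_2(A/\n)$.

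\section{Hecke Operators}

Let $W$ be a $\mathcal G$-module. For a polynomial $a\equiv1\bmod \n T$, let $\sqrt a$ be its square root in $1+T\cO$. For $\bc\in H(W)^{\Gamma(T^n)}$ put $T_a\bc=\sum M\bc$, where $M$ runs over
\[
\{M\in M_2(A):\det M=a,\ M\equiv\sqrt a\bmod T^n\}/\Gamma(T^n).
\]
The cosets correspond to the sublattices of index $a$ in $A^2$, so $T_a$ is independent of $n$. As usual, $T_a$ commutes with $G$, and $T_aT_b=T_{ab}$ in characteristic $p$. On $\cS_k(\n)$ it also commutes with $\SL_2(A/\n)$. For level $T$ and prime $a$ these are the operators of \cite{LM08}. For a system $\chi$ of eigenvalues of the $T_a$, we write $\cS(W)[\chi]$ for the eigenspace and $\cS(W)_\chi$ for the generalized eigenspace.

On $H(W)^{\Gamma_1(T^n)}$ there are also the usual operators $T'_a$, for nonzero $a\equiv1\bmod\n$. They are the sums over $\Sigma_a/\Gamma_1(T^n)$, where $\Sigma_a\subset M_2(A)$ consists of the matrices of determinant $a$ with bottom row $(0,1)$ modulo $T^n$. They are multiplicative in $a$, and
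\[
T'_a=T_a\langle\sqrt a\rangle\qquad\text{if } a\equiv1\bmod \n T.
\]
Put
\[
\Theta=\sum_{b_0,b_1\in\F}x(b_0+b_1T)\,\tau\ \in\F[G].
\]
It preserves the $\Gamma_1(T^n)$-invariants. If $T^j\equiv1\bmod\n$, then $T'_{T^{2j}}=\theta^{j(k-2)}\Theta^j$ on $\cS_k(\n)^{\Gamma_1(T^n)}$.

The next lemma applies the Chevalley--Warning argument to a sum of the kind used by Merel \cite{Mer94} for modular symbols.

\begin{lem}\label{poly}
Fix $k$, $\n$ and $n$. There is an integer $D$ with the following property. For every $d$, as $a$ ranges over the monic polynomials of degree $d$ congruent to $1$ modulo $\n$, the operator $T'_a$ on $\cS_k(\n)^{\Gamma_1(T^n)}$ is a polynomial of degree at most $D$ in the coefficients of $a$.
\end{lem}

\begin{proof}
Let $g$ and $\gamma$ run over representatives of $\Gamma_1(T)/\Gamma_1(T^n)$. The values $(gT'_a\bc)(\epsilon_0)$ determine $T'_a\bc$, and by (\ref{poincare})
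\[
(gT'_a\bc)(\epsilon_0)=\sum_\gamma\sum_{N\in g\Sigma_a\gamma^{-1}}\eta(N^{-1}\epsilon_0)\,N\bigl((\gamma\bc)(\epsilon_0)\bigr)
=\sum_{\det N=a}\eta(N^{-1}\epsilon_0)\Psi(N).
\]
Here $\Psi$ is built from functions of $N\bmod\n T^n$ and forms of degree $k-2$ in $N(\theta)$. So it is a polynomial in the coefficients of $N\in M_2(A)$, of degree at most some $D$ independent of $d$.

Write the adjugate of $N$ as $\mat{n_1}{n_2}{n_3}{n_4}$. Then $\eta(N^{-1}\epsilon_0)$ is $1$ if $\deg n_2<\deg n_1$ and $\deg n_3\le\deg n_4$. It is $-1$ if this holds after the rows are exchanged, and $0$ otherwise. The two cases are alike, so consider the first. Fix the degrees of $n_1$ and $n_4$, whose sum is $d$, and their leading coefficients, whose product is $1$. There remain $2d+1$ variables $\xi$. The condition $\det N=a$ consists of $d$ equations $Q_j(\xi)=a_j$ of degree at most two. The contribution is
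\[
\sum_{\xi\in\F^{2d+1}}\Psi(\xi)\prod_{j<d}\bigl(1-(Q_j(\xi)-a_j)^{q-1}\bigr).
\]
A monomial of degree $r$ in the $a_j$ has a coefficient of degree at most $D+2d(q-1)-2r$ in $\xi$. If $r>D$, this is less than $(2d+1)(q-1)$, so the sum over $\xi$ vanishes.
\end{proof}

\begin{prop}\label{ordinary}
Let $X=\cS_k(\n)[\chi]$. Every vector of $X^{N_0}$ is carried into $X^I$ by a power of $\Theta$.
\end{prop}

\begin{proof}
The space $X^{N_0}$ is the union of the finite-dimensional spaces $X^{\Gamma_1(T^n)}$. Let $Y$ be the part of $X^{\Gamma_1(T^n)}$ on which $\Theta$ is invertible. We must show $Y\subset X^I$.

Let $u\in1+T\cO$. Choose $b\in\n A$ with $b\equiv u\bmod T^n$. Choose an even $m>\max(n,\deg b)$ with $T^{m/2}\equiv1\bmod\n$, and so divisible by $p$ that $U=T'_{T^m}$ is semisimple on $Y$. For $J\subset\{1,\dots,D+1\}$ put
\[
a_J=T^{(D+2)m}+b\sum_{j\in J}T^{jm}.
\]
By Lemma \ref{poly}, the finite difference $\sum_J(-1)^{|J|}T'_{a_J}$ is zero. For $J\neq\emptyset$ we have $a_J=T^{m\min J}a'_J$, where $a'_J\equiv u\bmod T^n$ and $a'_J\equiv1\bmod\n$. Therefore, on $Y$,
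\[
U^{D+2}=-\langle\sqrt u\rangle\sum_{J\ne\emptyset}(-1)^{|J|}\chi(a'_J)\,U^{\min J}.
\]
So $\langle\sqrt u\rangle^{-1}$ is a Laurent polynomial in $U$, and is semisimple on $Y$. Its order is a power of $p$, hence it is the identity.

Thus $Y$ is fixed by the group $I(n)$ of elements of $I$ with lower left entry in $T^n\cO$. For $j\ge1$, the elements $x(b_0+b_1T)$ represent $I(j)/\tau I(j+2)\tau^{-1}$, so $\Theta$ maps $X^{I(j+2)}$ into $X^{I(j)}$. Since $\Theta Y=Y$, we get $Y\subset X^I$.
\end{proof}

\section{Newforms and $\cL$-invariants}

Representations of $G$ will be smooth, on $\F$-vector spaces. A nonzero one has nonzero $I$-invariants. Call a vector $u$ \emph{new} if it is fixed by $B$ and $\sum_{g\in G_i/B}gu=0$ for $i=0,1$. For cusp forms this is the definition of $T$-newforms by two traces used in \cite{BV22}.

Let $\St=C^\infty(\mathbb P^1(K_T),\F)/\F$ be the smooth Steinberg representation. Its $I$-invariants are spanned by $1_\cO$. A vector $u\in X$ is new exactly when there is a $G$-map $\phi_u:\St\to X$ with $\phi_u(1_\cO)=u$. In particular, new vectors are fixed by $\Theta$. Put
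\[
\Phi^j(X)=H^j(G_0,X)\oplus H^j(G_1,X)\oplus\bigoplus_{\omega\ne1}H^j(B,X\otimes\omega),
\]
where $\omega$ runs over the nontrivial characters of $B/I$. We call $X$ \emph{special} if $\Phi^0(X)=0$. Since $[G_i:B]\equiv1\bmod p$, this means that all of $X^I$ is new. Subrepresentations, extensions and increasing unions of special representations are special. If $X$ is injective over $I$, then $\Phi^1(X)=0$, because $I$ has index prime to $p$ in $G_0$, $G_1$ and $B$.

The argument for the next lemma is due to Hu \cite{Hu12} and Hauseux \cite{Hau18}.

\begin{lem}\label{nil}
Let $M\subset X$ be a space of new vectors, and suppose that every vector of $X^{N_0}$ is carried into $M$ by a power of $\Theta$. Then a $G$-map from $X$ to a special representation is zero if it kills $M$.
\end{lem}

\begin{proof}
The map $\St\otimes M\to X$ is injective on $I$-invariants, hence injective. Let $X'$ be its cokernel. As an $N_0$-module, $\St=C_c^\infty(K_T,\F)$ is acyclic. So $X^{N_0}$ maps onto $X'^{N_0}$, and $\Theta$ is locally nilpotent on $X'^{N_0}$.

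Let $u\in X'$ and $X_r=\F[N_0]\Theta^ru$. Since $\F[N_0]\Theta\subset\Theta\F[N_0]$, we have $X_{r+1}\subset\Theta X_r$. These spaces are finite-dimensional, so $\Theta$ maps $X_r$ bijectively onto $X_{r+1}$ for all large $r$. Then $X_r^{N_0}=0$, and hence $X_r=0$. Thus $\Theta$ is locally nilpotent on $X'$, and no quotient of $X'$ has a nonzero new vector.
\end{proof}

We define $\cL$-invariants as Teitelbaum \cite{Tei90}, Breuil \cite{Bre04} and Spie{\ss} \cite{Spi14} do over $p$-adic fields. Let $\Hom(K_T^\times,\F)$ denote the locally constant homomorphisms, and let $\lambda$ be one of them. For a nonzero column vector $\xi$ with $z=\xi_1/\xi_2$, put $\tilde\lambda(\xi)=\lambda(\xi_2)$ if $z\in\cO$, and $\tilde\lambda(\xi)=\lambda(\xi_1)$ otherwise. Then
\[
\kappa_\lambda(g)(z)=\tilde\lambda(g^{-1}\xi)-\tilde\lambda(\xi)
\]
is a cocycle with values in $\St$. The cocycle $\kappa_\ord$ is $0$ on $G_0$ and equals $(g-1)1_\cO$ on $G_1$. Also
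\begin{equation}\label{kappa}
\kappa_\ord(\tau)=1_{T\cO}+1_{T^2\cO},\qquad
\kappa_\lambda(\tau)=\lambda\cdot1_{\cO\smallsetminus T^2\cO}\quad\text{if }\lambda(T)=0.
\end{equation}

Suppose $\Phi^0(X)=\Phi^1(X)=0$. A class in $H^1(G,X)$ is then represented by a unique cocycle vanishing on $G_0$. On $G_1$ this cocycle is $(g-1)u$ for a unique $u\in X^B$. As $G_0$ and $G_1$ generate $G$, the map $u\mapsto[\phi_u\kappa_\ord]$ is an isomorphism $X^I\to H^1(G,X)$. The \emph{$\cL$-invariants} are the operators $\cL_\lambda$ on $X^I$ defined by
\begin{equation}\label{Ldef}
[\phi_u\kappa_\lambda]=[\phi_{\cL_\lambda u}\kappa_\ord].
\end{equation}
They are linear in $\lambda$ and functorial in $X$, and $\cL_\ord=1$.

\section{The Affine Steinberg Module}

Let $e_n,f_n,h_n$, $n\in\mathbb Z$, be the usual generators of $\widehat{\mathfrak{sl}}_2$. Let $V_{\mathbb Q}$ be the simple integrable module of level $\ell=2p-2$ whose highest weight vector satisfies $h_0v=(p-1)v$. Its highest weight is $(p-1)\rho$. We give it a bidegree $(d,w)$. The vector $v$ has bidegree $(0,0)$, and $e_n$, $f_n$, $h_n$ add $(-n,1)$, $(-n,-1)$, $(-n,0)$, respectively. We call $d$ the \emph{degree} and $2d-w$ the \emph{height}; both are nonnegative. We use the following standard facts from \cite{Kac90} and \cite{Gar80}.

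\begin{itemize}
\item[(a)] By the Weyl--Kac formula and the denominator identity, the character of $V_{\mathbb Q}$ is $e^{(p-1)\rho}\prod_{\alpha>0}(1-e^{-p\alpha})/(1-e^{-\alpha})$.

\item[(b)] The lattice $V_{\mathbb Z}$ generated from $v$ by the divided powers of $f_0$ and $e_{-1}$ is stable under all $e_n^{(j)}$ and $f_n^{(j)}$. So is its dual for the contravariant form $(\ ,\ )$, under which $e_n$ is adjoint to $f_{-n}$. Over a field $E$, the operators $x(bT^n)=\sum b^je_n^{(j)}$ and $y(bT^n)=\sum b^jf_n^{(j)}$ define a projective representation of $\SL_2(E((T)))$, whose Steinberg symbol is the tame symbol raised to the power $\pm\ell$. The subgroup $\SL_2(E[[T]])$ acts linearly and algebraically.

\item[(c)] The Sugawara operators
\[
S_n=\sum_{i+j=n}{:}\,e_if_j+f_ie_j+\tfrac12h_ih_j\,{:}
\]
satisfy $[S_n,X_m]=-4pmX_{m+n}$ for $X=e,f,h$. The operators $S_n/4p$ satisfy the Virasoro relations with central charge $3(p-1)/p$. On a highest weight vector with $h_0=a$, the operator $S_0$ is $a(a+2)/2$.
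\end{itemize}

Let $V_1$ and $\nabla_1$ be the two lattices tensored with $\F$. The image $L_1$ of $V_1\to\nabla_1$ is the simple quotient of $V_1$.

Let $\mathbf I$ be the pro-unipotent group with $\mathbf I(\F)=I$. Its Lie algebra $\mathfrak i$ is spanned by the $e_n$ with $n\ge0$ and the $f_n,h_n$ with $n\ge1$. Write its elements as $y(c)\langle a\rangle x(b)$. Its coordinate ring $\cR$ is the polynomial ring in the free coefficients of $a$, $b$ and $c$. There is one variable for each positive root, and we grade $\cR$ by the heights of these roots. Let $\bar\cR$ be the quotient of $\cR$ by the $p$th powers of the variables. Let $\cR'$ consist of the $\varphi\in\cR$ such that $\varphi(x(\beta)g)$ and $\varphi(y(\beta T)g)$ have degree less than $p$ in the scalar $\beta$.

\begin{lem}\label{baby}
The matrix coefficient map $u\mapsto(g\mapsto(gu,v))$ and the reduction map give bijections $\nabla_1\to\cR'\to\bar\cR$.
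\end{lem}

\begin{proof}
The first map lands in $\cR'$ because $f_0^{(j)}v=e_{-1}^{(j)}v=0$ for $j\ge p$. It is injective because $v$ generates $V_1$. The kernel of the second map is graded and stable under the left invariant derivations. A nonzero homogeneous element of least height in it is killed by all of them, so it is a $p$th power. A $p$th power in $\cR'$ is left invariant under $x(\beta)$ and $y(\beta T)$. These generate a dense subgroup of $\mathbf I$, since $e_0$ and $f_1$ generate $\mathfrak i$. So the element is a constant, which is absurd. Both maps are therefore injective, and by (a) they are bijective.
\end{proof}

Dually, $V_1$ is free on $v$ over the restricted enveloping algebra of $\mathfrak i^\dagger$. In this algebra $e_{-n}^p=f_{-n}^p=0$ and $h_{-n}^p=h_{-np}$.

By (c), $[S_n,e_m^{(j)}]=-4pm\,e_{m+n}e_m^{(j-1)}$, and likewise for $f$. So the $S_n$ are commuting module endomorphisms of $V_1$ and $\nabla_1$. Let $Z_1$ be the polynomial ring over $\F$ in variables $s_n$ of degree $n$, for $n\ge1$ prime to $p$, and let $Z_1^+$ be the ideal they generate. We let $s_n$ act as $S_{-n}$ on $V_1$, and as its adjoint $S_n$ on $\nabla_1$. The first assertion below contains Mathieu's character formula \cite{Mat96} for $\widehat{\mathfrak{sl}}_2$.

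\begin{prop}\label{center}
The $Z_1$-module $V_1$ is free, and $V_1/Z_1^+V_1=L_1$. The common kernel in $V_1$ of the $e_n$, $n\ge0$, lies in $w\ge0$, and its part with $w=0$ is $Z_1v$.
\end{prop}

\begin{proof}
Let $\mathfrak f$ be the span of the $f_{-n}$, $n\ge0$. By the Poincar\'e--Birkhoff--Witt theorem, $V_1/\mathfrak fV_1$ lies in $w\ge0$. Its part $\bar V$ with $w=0$ is free on $v$ over $\F[h_{-n}:p\nmid n]$. Moving each $f$ to the left in $S_{-n}v$ gives
\[
S_{-n}v\equiv\Bigl(nh_{-n}+\tfrac12\sum_{0<i<n}h_{-i}h_{i-n}\Bigr)v\pmod{\mathfrak fV_1}.
\]
Hence $\bar V$ is also free on $v$ over $Z_1$.

Put $M=V_1/Z_1^+V_1$. Suppose that the surjection $M\to L_1$ has a kernel, and let $u\neq0$ be a homogeneous vector of least height in it. This is a highest weight vector, so $a=p-1+2w$ lies between $0$ and $2p-2$. Comparing the values of $S_0$ on $u$ and $v$ gives $(a+1)^2\equiv0\bmod p$. Thus $w=0$. Since $d>0$ and $\bar V/Z_1^+\bar V=\F v$, we have $u\in\mathfrak fM$. Therefore
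\[
u_m=f_{-m+1}^{(p-1)}\cdots f_{-1}^{(p-1)}f_0^{(p-1)}u
\]
vanishes for large $m$. On the other hand, the weight of $u_m$ takes the value $p-1$ on the coroot $h_0+m\ell$ of the pair $(e_m,f_{-m})$. So if $u_m$ is a Weyl group translate of $u$, then $u_{m+1}$ is its image under the corresponding reflection, up to sign. By induction no $u_m$ vanishes. This contradiction proves $M=L_1$.

List the monomials of $Z_1$ as $\mu_1,\mu_2,\dots$ in order of degree, and put $F_j=\sum_{i\ge j}\mu_iV_1$. Multiplication by $\mu_j$ maps $L_1$ onto $F_j/F_{j+1}$. This quotient is nonzero, as one sees in $\bar V$, so it is isomorphic to $L_1$. This proves freeness.

The common kernel of the $e_n$ in the self-dual module $L_1$ is dual to $L_1/\mathfrak fL_1$, whose part with $w\le0$ is $\F v$. The last assertion follows by using the filtration $F_j$, which is finite in each bidegree.
\end{proof}

We also need changes of the coordinate $T$. Let $E$ be an $\F$-algebra, and let $\sigma$ be the automorphism of $E((T))$ with $\sigma(T)=T+\sum_{n\ge1}\alpha_nT^{n+1}$.

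\begin{lem}\label{coord}
There is an automorphism $\sigma$ of $V_1\otimes E$ which fixes $v$ and conjugates $x(b)$ and $y(b)$ into $x(\sigma b)$ and $y(\sigma b)$. It normalizes $Z_1\otimes E$, and
\[
\sigma s_n\sigma^{-1}=s_n+n^3\alpha_n+P_n,
\]
where $P_n$ is a polynomial in the $s_m$ and $\alpha_m$ with $m<n$ that vanishes when these $\alpha_m$ do.
\end{lem}

\begin{proof}
Take the $\alpha_n$ to be indeterminates of degree $n$ over $\mathbb Z$. The automorphism $\sigma$ of the completed Lie algebra preserves the Borel subalgebra and the highest weight. So it is induced by a unique operator fixing $v$. This operator is homogeneous. It preserves $V_{\mathbb Z}[\alpha]$, because $\sigma(e_n^{(j)})$ is an integral combination of products of divided powers, and likewise for $f$.

Modulo $p$, the operator $\sigma s_n\sigma^{-1}$ is a module endomorphism preserving $w$. By Proposition \ref{center} it sends $v$ into $Z_1[\alpha]v$. Hence it lies in $Z_1[\alpha]$, and it is homogeneous of degree $n$. It remains to find the coefficient of $\alpha_n$. By (c), the coefficient of $\alpha_n$ in $\sigma$ is $-S_n/4p$, and the Virasoro relations give
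\[
-\tfrac1{4p}S_nS_{-n}v=-\bigl(n(p^2-1)+(p-1)(n^3-n)\bigr)v\equiv n^3v\pmod p.\qedhere
\]
\end{proof}

\section{The Representations $\pi(\cL)$}

Let $V$, $\nabla$, $L$ and $Z$ be the $\nu$-fold tensor powers of $V_1$, $\nabla_1$, $L_1$ and $Z_1$. We again write $v$ for $v^{\otimes\nu}$. Let $x(b)$ and $y(b)$ act on the $i$th factor, $0\le i<\nu$, after the coefficients of $b$ are raised to the power $p^i$. The tame symbol then occurs with exponent $\pm2(q-1)$, so we obtain smooth representations of $G$. We have $(gu,u')=(u,g^\dagger u')$ for $g\in\Delta$.

Write $s_{n,i}$ for $s_n$ in the $i$th factor. The module $V$ is free over $Z=\F[s_{n,i}]$, and $V/Z^+V=L$. Dually, list the monomials $\mu_j$ of $Z$ in order of degree, and let $\nabla^j$ be the common kernel of the $\mu_i$ with $i>j$. Then
\begin{equation}\label{filt}
\nabla=\bigcup_j\nabla^j,\qquad \mu_j:\nabla^j/\nabla^{j-1}\xrightarrow{\ \sim\ }L.
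\end{equation}

The vector $v$ is new. Indeed, $\langle a\rangle v=a^{q-1}v=v$ for $a\in\F^\times$. Also $y(a)v$ is a polynomial of degree $q-1$ in $a$ with leading coefficient $\mat01{-1}0v$. So the sum over $G_0/B$ vanishes, and the same argument applies to $G_1$.

Let $E$ be an integral domain over $\F$, and let $\sigma=(\sigma_i)$ be a $\nu$-tuple of coordinate changes over $E$. Compose the action on the $i$th factor with $\sigma_i$. This does not change the tame symbol, so it gives representations $\nabla^\sigma$ and $L^\sigma$ of $G$ on $\nabla\otimes E$ and $L\otimes E$.

\begin{prop}\label{inj}
The map $u\mapsto(g\mapsto(gu,v))$ is an $I$-isomorphism $\nabla^\sigma\to C^\infty(I,E)$.
\end{prop}

\begin{proof}
Let $\varphi_\alpha$ be the matrix coefficients of a homogeneous basis $u_\alpha$ of $\nabla_1$ defined over $\F_p$. By Lemma \ref{baby} they are a basis of $\cR$ over its subring of $p$th powers. So the products $\prod_i\varphi_{\alpha_i}^{p^i}$ are a basis of $\cR/(\xi^q)$, where $\xi$ runs over the variables. This ring is the associated graded ring of $\cR/(\xi^q-\xi)=C^\infty(I,\F)$. A coordinate change alters each variable by terms of smaller height. Hence $\bigotimes_iu_{\alpha_i}$ maps to $\prod_i\varphi_{\alpha_i}^{p^i}$ plus terms of smaller height.
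\end{proof}

\begin{cor}\label{fiber}
Let $M$ be $Z$, or a $Z\otimes C$-module of finite dimension over $C$. Then $X=V\otimes_ZM$ satisfies $X^I=v\otimes M$ and $\Phi^0(X)=\Phi^1(X)=0$.
\end{cor}

\begin{proof}
Since $V$ is flat, it suffices to treat $M=E$ for a homomorphism $\zeta$ from $Z$ to a domain $E$. By Lemma \ref{coord} we can solve the equations $\zeta(\sigma_i^{-1}s_{n,i}\sigma_i)=0$ successively for the coefficients of $\sigma_i^{-1}$. Then $\sigma$ induces an isomorphism $X\cong L^\sigma$. By Proposition \ref{inj} its $I$-invariants are $Ev$, so it is special. By (\ref{filt}), $\nabla^\sigma/L^\sigma$ is special too. As $\Phi^1(\nabla^\sigma)=0$, the long exact sequence gives $\Phi^1(L^\sigma)=0$.
\end{proof}

In particular $V$ has $\cL$-invariants. They commute with $Z$, so $\cL_\lambda$ acts on $V^I=Zv$ as multiplication by an element $z_\lambda\in Z$. Our next goal is to show that these elements generate $Z$.

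Give $V$ the sum of the bidegrees of its factors, so that $s_{n,i}$ has degree $n$. Put $Q=\nu(p-1)$. On each factor, $\tau$ conjugates $e_n$ to $e_{n+2}$ and $f_n$ to $f_{n-2}$. It sends $v$ to a multiple of $f_{-1}^{(p-1)}f_0^{(p-1)}v$, being a product of the first two reflections in the proof of Proposition \ref{center}. So on $V$
\begin{equation}\label{tau}
\tau:(d,w)\longmapsto(d-2w+Q,\ w-2Q).
\end{equation}
The sum $\sum_{a\in\F}a^N$ vanishes unless $N$ is a positive multiple of $q-1$, and such an $N$ is not a sum of fewer than $Q$ powers of $p$. Hence, for $\alpha\ge0$, the components of the operator
\begin{equation}\label{moment}
\sum_{a\in\F}a^{\alpha p^i}x(aT^m)\quad\text{have bidegrees}\quad(-m\beta,\beta),\quad\beta\ge Q-\alpha.
\end{equation}

Let $\lambda_n(b)$ be the coefficient of $T^n$ in $Tb'/b$. The characters $\lambda_{n,i}=\lambda_n^{p^i}$, for $n\ge1$ prime to $p$ and $0\le i<\nu$, together with $\ord$ form a basis of $\Hom(K_T^\times,\F)$.

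\begin{thm}\label{gen}
For $\lambda=\lambda_{n,i}$, the element $z_\lambda+n^{-2}s_{n,i}$ is a polynomial in the $s_{m,j}$ with $m<n$. Consequently $Z$ is the polynomial ring on the $z_{\lambda_{n,i}}$.
\end{thm}

\begin{proof}
We first show that $z_\lambda$ has degree at most $n$. Let $v_m=\phi_v(1_{T^m\cO})$. Then $v_0=v$, $v_1=-\mat01{-1}0v$ and $v_{m+2}=\tau v_m$. So $v_m$ has bidegree $(Q\binom m2,-Qm)$. Define a linear map $\mathrm{pr}$ on $V$ to be $\tau^m$ on the part with $w=2mQ$, for each $m\in\mathbb Z$, and zero for all other $w$. It kills $(\tau-1)V$. Evaluate (\ref{Ldef}) at $\tau$, use (\ref{kappa}), and apply $\mathrm{pr}$. This gives
\[
z_\lambda v=\mathrm{pr}(J_0+J_1),\qquad J_r=\sum_b\lambda(b)\,x(b)\,v_{r+n+1},
\]
where $b=T^r(b_0+\dots+b_nT^n)$ with $b_j\in\F$ and $b_0\ne0$.

Now $\lambda(b)$ is a combination of monomials $\prod_{j\ge1}(b_j/b_0)^{\alpha_jp^i}$ with $\sum j\alpha_j=n$. Consider a term in which $x(b_jT^{r+j})$ raises $w$ by $Q+\delta_j$. By (\ref{moment}) we have $\delta_j\ge-\alpha_j$ for $j\ge1$. The term therefore has
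\[
w=-rQ+\sum_j\delta_j,\qquad d=-\sum_j(r+j)\delta_j\le n-r(w+rQ).
\]
If $w=2mQ$, then by (\ref{tau}) its image under $\mathrm{pr}$ has degree
\[
d-Qm(2m+1)\le n-\tfrac12Q(2m+r)(2m+r+1)\le n.
\]
Thus $z_\lambda=\sum_jc_js_{n,j}+P$, with $c_j\in\F$ and $P$ a polynomial in the $s_{m,j}$, $m<n$.

Next let $a\in\F$, and let $\sigma$ be the automorphism $T\mapsto T+aT^{n+1}$ of $K_T$. Let it act on the $j$th factor of $V$ by Lemma \ref{coord}, with $a^{p^j}$ in place of $a$. This is compatible with its actions on $G$ and on $\St$. By transport of structure, $\sigma z_\lambda\sigma^{-1}=z_{\lambda\circ\sigma^{-1}}$. Since $\sigma$ is trivial on $\cO/T^{n+1}$, we have $\lambda\circ\sigma^{-1}=\lambda-na^{p^i}\ord$. By Lemma \ref{coord}, $\sigma$ fixes $P$ and adds $n^3a^{p^j}$ to $s_{n,j}$. So $\sum_jc_jn^3a^{p^j}=-na^{p^i}$ for all $a\in\F$, which determines the $c_j$.
\end{proof}

Let $\cL:\Hom(K_T^\times,\F)\to C$ be an $\F$-linear map with $\cL(\ord)=1$. By the theorem there is a unique homomorphism $Z\to C$ with $z_\lambda\mapsto\cL(\lambda)$, and we define
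\[
\pi(\cL)=V\otimes_ZC.
\]
By Corollary \ref{fiber} and its proof, $\pi(\cL)$ is a twist $L^\sigma$. It is admissible, its $I$-invariants form a line, and $\cL_\lambda$ acts on this line by $\cL(\lambda)$. So different $\cL$ give nonisomorphic representations.

\begin{remark}
The new vector generates only the subrepresentation $\St\otimes C$ of $\pi(\cL)$. The map $\lambda\mapsto[\kappa_\lambda]$ is injective, because $G$ is perfect and transitive on nonzero column vectors. The class $[\kappa_\lambda]-\cL(\lambda)[\kappa_\ord]$ dies in $\pi(\cL)$. Hence the quotient by $\St\otimes C$ has infinite-dimensional $G$-invariants, and $\pi(\cL)$ has infinite length.
\end{remark}

\begin{prop}\label{unique}
A $G$-map $\phi$ from $V$ to a special representation $X$ is zero if $\phi(v)=0$.
\end{prop}

\begin{proof}
Since $X^{G_0}=X^{G_1}=0$, the map $u\mapsto[\phi_u\kappa_\ord]$ is injective on $X^I$. So by (\ref{Ldef}), if $\phi$ kills $u\in Zv$, then it kills every $z_\lambda u$. By Theorem \ref{gen} it kills $Zv$. It remains to check the hypothesis of Lemma \ref{nil} for $M=Zv$.

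Let $u\in V^{N_0}$, and let $u_0$ be its component with least $w$. For $n\ge0$ the function $a\mapsto x(aT^n)u$ on $\F$ is constant. Write it as a polynomial of degree less than $q$. The coefficient of $a^{p^i}$ is obtained from $u$ by $e_n$ in the $i$th factor, plus operators that raise $w$ by more than one. So $u_0$ is killed by all these $e_n$ in every factor. By Proposition \ref{center}, either $u_0\in Zv$ or it has $w>0$. Thus $u$ is the sum of an element of $Zv$ and terms with $w>0$. By (\ref{tau}) and (\ref{moment}), $\Theta$ does not decrease $w$, and it decreases $d$ by at least $2w$. So a power of $\Theta$ kills the terms with $w>0$.
\end{proof}

\section{Cusp Forms for $\Gamma(\n T^n)$}

Let $k\ge2$, and let $\chi$ be a system of eigenvalues occurring in $\cS_k(\n)$. In this section we assume
\begin{equation}\label{hyp}
\text{every $\chi$-eigenform in $S_k(\Gamma_1(\n T))$ is new.}
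\end{equation}
This is equivalent to $X=\cS_k(\n)_\chi$ being special. Indeed, a nonzero summand of $\Phi^0(X)$ would contain an eigenform fixed by the $p$-group $\Gamma_1(\n)/\Gamma(\n)$, and this eigenform would not be new. As $X$ is a direct summand of $\cS_k(\n)$, we also have $\Phi^1(X)=0$. So the $\cL$-invariants act on $X^I$. The key point is

\begin{lem}\label{ext}
For every $\bc\in X^I$ there is a $G$-map $V\to X$ sending $v$ to $\bc$.
\end{lem}

We first draw the consequence. By the lemma and Proposition \ref{unique}, $\Hom_G(V,X)=X^I$. This makes $X^I$ a $Z$-module. By functoriality $z_\lambda$ acts as $\cL_\lambda$, and $Z$ commutes with the Hecke operators. Let $M=X^I[\chi]$ and $Y=V\otimes_ZM$. The evaluation map $Y\to X[\chi]$ is injective on $Y^I=M$, hence injective. By Corollary \ref{fiber}, $\Phi^1(Y)=0$, so $X[\chi]/Y$ is special. The projection of $X[\chi]$ onto this quotient kills $M$. It is therefore zero, by Proposition \ref{ordinary} and Lemma \ref{nil}. This gives

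\begin{thm}\label{main}
Let $q$ be odd, $k\ge2$, and $\n$ prime to $T$. Let $\chi$ satisfy $(\ref{hyp})$, and let $M$ be the $\chi$-eigenspace of $S_k(\Gamma(\n)\cap\Gamma_1(T))$. Then $z_\lambda\mapsto\cL_\lambda$ makes $M$ a $Z$-module, and there is a unique $G$-isomorphism
\[
V\otimes_ZM\ \xrightarrow{\ \sim\ }\ \bigcup_{n\ge1}S_k(\Gamma(\n T^n))[\chi]
\]
sending $v\otimes\bc$ to $\bc$.
\end{thm}

By uniqueness the isomorphism commutes with $\SL_2(A/\n)$. Since $V$ is free over $Z$, we may take invariants under any subgroup.

\begin{cor}\label{local}
Let $\Gamma(\n)\subset\Gamma\subset\SL_2(A)$, and let $\chi$ satisfy $(\ref{hyp})$. Suppose that $S_k(\Gamma\cap\Gamma_1(T))[\chi]$ is spanned by one nonzero form, with $\cL$-invariant $\cL$. Then
\[
\bigcup_{n\ge1}S_k(\Gamma\cap\Gamma(T^n))[\chi]\cong\pi(\cL).
\]
Two such forms, of any weights and tame levels, have isomorphic eigenspaces if and only if they have the same $\cL$-invariant.
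\end{cor}

To prove Lemma \ref{ext} we deform the coefficients. Let $R_0=C\otimes_\F A/\n$. Let $\mathcal P$ be the space of polynomial functions of degree at most $N$ on the $C$-vector space $M_2(R_0)$, with the action by right translation. Put $\widetilde W=W_k\otimes\mathcal P$. For large $N$, restriction to $\SL_2(A/\n)$ gives a $\mathcal G$-surjection $\widetilde W\to W_{k,\n}$. The group $\mathcal G$ acts on $\mathcal P$ through $\SL_2(A/\n)$, so $\widetilde W$ also embeds in a sum of copies of $W_{k,\n}$. Hence $\widetilde X=\cS(\widetilde W)_\chi$ is special and $\widetilde X^I$ maps onto $X^I$. It suffices to prove the lemma for $\widetilde X$.

The advantage of $\widetilde W$ is that it is an algebraic representation of $\GL_2(R)$, where $R=C\times R_0$. The group $\Delta$ acts through $T\mapsto\vartheta=(\theta,\ T\bmod\n)\in R^\times$. For a $C[t,t^{-1}]$-algebra $E$, let $W_E$ be $\widetilde W\otimes_CE$ with $\Delta$ acting through $T\mapsto t\vartheta$.

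\begin{lem}\label{generic}
Let $E$ be a field containing $C(t)$. For every new $\bc\in\cS(W_E)$ there is a $G$-map $V\to\cS(W_E)$ sending $v$ to $\bc$.
\end{lem}

\begin{proof}
First let $E=C((1/t))$, with the $1/t$-adic topology. Since $1/T$ maps to $t^{-1}\vartheta^{-1}$, the completed group algebra $\F[[I^\dagger]]$ acts continuously on $W_E$. Let $\widehat V\supset V$ be the full dual of $\nabla$. It is profinite, and each element of $\Delta$ acts on it continuously. By Proposition \ref{inj} it is free on $v$ over $\F[[I^\dagger]]$. So there is a continuous $I^\dagger$-map
\[
\psi:\widehat V\to W_E,\qquad\psi(v)=\bc(\epsilon_0).
\]

Regard $\St$ as a subspace of $V$ by $\phi_v$. It is spanned by the translates of $v$ under $\Gamma_1(T)^\dagger$. This is the statement that a harmonic cocycle vanishing on the stable edges is zero, with the places $0$ and $\infty$ exchanged. These translates span a dense subspace of $\widehat V$. As $\Gamma_1(T)^\dagger$ fixes $\epsilon_0$, we have $\psi(u)=\phi_\bc(u)(\epsilon_0)$ for all $u\in\St$. Now put
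\[
\phi(u)(g\epsilon_0)=g\,\psi(g^{-1}u),\qquad g\in\Delta.
\]
For $u\in\St$ this is the cocycle $\phi_\bc(u)$. The conditions that it be well defined and harmonic are closed conditions on $u$, so they hold on all of $\widehat V$. We obtain a $\Delta$-map $\phi:V\to H(W_E)$ with $\phi(v)=\bc$. Since $V$ is smooth, $\phi$ is a $G$-map into $\cS(W_E)$.

The case $E=C(t)$ follows on composing with a $C(t)$-linear projection $C((1/t))\to C(t)$. For general $E$, the new vectors are spanned by those defined over $C(t)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ext}]
Let $\Lambda=C[[t-1]]$, with fraction field $E$. Nonzero polynomials prime to $\n$ map to units of $R\otimes\Lambda$. So $\mathcal G$ acts on $W_\Lambda$, and the $T_a$ act on $\cS(W_\Lambda)$. At each level they generate a finite commutative $\Lambda$-algebra, which is a product of local rings. The factors belonging to $\chi$ cut out a direct summand $\mathcal A$ of the $G$-module $\cS(W_\Lambda)$. It is torsion free, and $\mathcal A/(t-1)=\widetilde X$.

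The finitely generated module $\Phi^0(\mathcal A)$ has reduction contained in $\Phi^0(\widetilde X)=0$, so $\mathcal A$ is special. The quotient $(\mathcal A\otimes E)/\mathcal A$ is special too, being a union of successive extensions of $\widetilde X$.

Let $\bc\in\widetilde X^I$. By Lemma \ref{free} it lifts to $\tilde\bc\in\mathcal A^I$, and $\tilde\bc$ is new. Lemma \ref{generic}, followed by the projection onto the summand, gives $\phi:V\to\mathcal A\otimes E$ with $\phi(v)=\tilde\bc$. The induced map to $(\mathcal A\otimes E)/\mathcal A$ kills $v$, so it is zero by Proposition \ref{unique}. Thus $\phi(V)\subset\mathcal A$, and reduction modulo $t-1$ gives the required map.
\end{proof}

\section{Cusp Forms for $\Gamma(T^n)$}

From now on $\n=1$. We first show that Theorem \ref{main} applies to every newform. Normalize the absolute value of $C$ by $|\theta|=q$. For bounds on Hecke eigenvalues in level one, compare \cite{dV26}.

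\begin{prop}\label{auto}
Let $\chi$ occur in $S_k(\Gamma_1(T))$, and let $P=1+T$. If some $\chi$-eigenform is new, then $|\chi(P)|=q^{k/2-1}$. If $|\chi(P)|=q^{k/2-1}$, then $(\ref{hyp})$ holds.
\end{prop}

\begin{proof}
Let $\bc\ne0$ be a $\chi$-eigenform that is either new or in one of the summands of $\Phi^0$. For $g\in\GL_2(K_\infty)$ put
\[
\Psi(g)=\theta^{(k/2-1)\deg\det g}\,g^{-1}\bc(g\epsilon_0).
\]
The sup norm of $\Psi(g)$ depends only on the $\Gamma_1(T)$-orbit of $g\epsilon_0$, and it is zero for almost all orbits \cite{Tei91}. Scale $\Psi$ to have maximum $1$, and reduce it modulo the maximal ideal. The coordinates of the reduction span a representation of the pro-$p$ Iwahori subgroup $J$ of $\GL_2(K_\infty)$ fixing $\epsilon_0$. Let $\psi\ne0$ be a right $J$-invariant function in this span. It is invariant under the scalar matrices $T$ and $P$, and it inherits from $\bc$ every linear relation among left translates by $\Delta$. Moreover $\theta^{1-k/2}\chi(P)$ is integral, and its reduction $\mu$ satisfies
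\[
\mu\psi(g)=\psi(\diag(P,1)g)+\sum_{b\in\F}\psi(\diag(1,P)x(b)g).
\]

We claim that $\psi$ is supported over the stable edges if $\bc$ is new or $\mu\ne0$. Let $g$ be a monomial matrix with $g\epsilon_0=\pm\epsilon_j$, $j>0$. Then $g^{-1}x(b)g\in J$, so sums over $b$ have $q$ equal terms and vanish. If $\bc$ is new, then
\[
\psi(g)=-\sum_b\psi\bigl(\mat01{-1}0x(b)g\bigr)=0.
\]
If $\mu\ne0$, then $\mu\psi(g)=\psi(\diag(T,1)g)$, and $\psi(g)=0$ by descending induction on $j$. For $j<0$ the argument is the same, using $G_1$ and the representatives $\diag(1,P)$ and $\diag(P,1)y(bT)$.

Assume one of these two cases, and let $g\epsilon_0=\pm\epsilon_0$. For $b\ne0$ we have
\[
y(-T/b)\,\diag(1,P)\,x(b)=\mat1b{-T/b}1\in\langle b\rangle\mat01{-T}0J.
\]
As $g$ normalizes $J$, we obtain
\[
\mu\psi(g)=\sum_{b\in\F^\times}\psi\bigl(\langle b\rangle\mat01{-T}0g\bigr).
\]
If $\bc$ is new, the right side is $-\psi(\mat01{-T}0g)$. This is not identically zero, so $\mu\ne0$. Conversely, suppose $\mu\ne0$. By the same formula, $\bc$ cannot transform by a nontrivial character of $B/I$. Nor can it be fixed by $G_0$ or $G_1$, since each $\Delta\cap G_i$ carries $\epsilon_0$ to an unstable edge. So $\Phi^0$ contains no $\chi$-eigenform.
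\end{proof}

We now describe the whole space $\cS(\F)$ of weight two forms with values in $\F$. Let $\widehat Z$ be the completion of $Z$ with respect to the degree. It acts on $\nabla$, and the dual $\widehat V$ of $\nabla$ is topologically free over it. We shall use two published results. Call the \emph{ordinary part} of an admissible representation the part of its $N_0$-invariants on which $\Theta$ is invertible. Hauseux \cite{Hau18} proved that this is an exact functor. Hattori \cite{Hat22} proved that $T'_a$ is the identity on the ordinary part of $S_2(\Gamma_1(T^n))$ for every monic prime $a$.

\begin{thm}\label{RT}
There is a $G$-isomorphism $\cS(\F)\cong\nabla$, and $\End_G(\nabla)=\widehat Z$. The rule $[a]\mapsto T_a$ extends to an isomorphism
\[
\F[[1+T\cO]]\ \xrightarrow{\ \sim\ }\ \widehat Z.
\]
So the dual of $\cS(\F)$ is topologically free over the completed Hecke algebra. The only Hecke eigenspace in $\cS(\F)$ is $L$.
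\end{thm}

\begin{proof}
For $u\in\nabla$ and $g\in\Delta$ put $\bc_u(g\epsilon_0)=(g^{-1}u,v)=(u,(g^\dagger)^{-1}v)$. Since $v$ is new, this is a well defined harmonic cocycle. By Lemma \ref{free} and Proposition \ref{inj}, $u\mapsto\bc_u$ is an isomorphism. The $I$-invariants are spanned by $v$, so there is only one eigenspace. By Theorem \ref{main} it is the image $L$ of $V\to\nabla$.

By Proposition \ref{unique}, $\Hom_G(L,\nabla)=\F$. So if an endomorphism kills $\nabla^{j-1}$, then by (\ref{filt}) it agrees on $\nabla^j$ with a multiple of $\mu_j$. Hence $\End_G(\nabla)=\widehat Z$, and $T_a\in\widehat Z$. The common kernel of the $T_a-\chi(a)$ is $L$, and $\widehat V$ is topologically free. So these elements generate the maximal ideal of $\widehat Z$ topologically, and the $T_a$ generate a dense subalgebra.

The image of a nonzero endomorphism of $\nabla$ contains $v$. By exactness, $\widehat Z$ therefore acts faithfully on the ordinary part. The group $1+T\cO$ also acts there, through $a\mapsto\langle\sqrt a\rangle^{-1}$. By Lemma \ref{free}, $\cS(\F)^{\Gamma_1(T^n)}$ is free over the group algebra of $(1+T\cO)/(1+T^n\cO)$, and so is its nonzero ordinary summand. Thus $\F[[1+T\cO]]$ acts faithfully as well.

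Finally let $a\equiv1\bmod T$ have leading coefficient $c$. By Hattori's theorem, $T'_a=T'_c$ on the ordinary part, and $T'_c$ has order prime to $p$. But $T'_a=T_a\langle\sqrt a\rangle$ is a scalar times a unipotent operator, and $T'_c$ fixes $v$. So $T'_a=1$, that is, $T_a=\langle\sqrt a\rangle^{-1}$ on the ordinary part. The two compact algebras thus have the same image there, and the theorem follows.
\end{proof}

\begin{remark}
The theorem governs all weights. Let $W_k^\circ$ be the $\F[\theta]$-form of $W_k$. Modulo $\theta^r$, a matrix congruent to $\sqrt a$ modulo $T^r$ acts on it by the scalar $a(\theta)^{k/2-1}$. So the $\theta$-adic completion of the integral weight $k$ forms of $T$-power level is $\nabla\,\widehat\otimes\,W_k^\circ$, and $a(\theta)^{1-k/2}T_a$ acts through the first factor. The completed Hecke algebra in each weight is therefore the Iwasawa algebra of $1+T\cO$ over $\F[[\theta]]$. By class field theory, this is the ring of deformations of the trivial Galois character that are unramified outside $T$ and split at $\infty$. This is an $R=\mathbb T$ theorem for tame level one.
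\end{remark}

\section{Examples}

Let $k=2j+2\le q$. Li and Meemark \cite{LM08} found a basis $\bc_0,\dots,\bc_{k-2}$ of $S_k(\Gamma_1(T))$ with
\[
T_{1+T}\,\bc_i=\sum_l\tbinom il\tbinom{k-2-i}l(-\theta)^l\,\bc_i .
\]

\smallskip
\noindent\textbf{(i)} The eigenvalue of $\bc_j$ has degree $j$, and all the others have smaller degree. By Proposition \ref{auto}, $\bc_j$ is a new eigenform of multiplicity one. By Corollary \ref{local}, its eigenspace in the tower is some $\pi(\cL_j)$. Its generalized eigenspace is isomorphic to $C^\infty(I,C)$ over $I$, and so has dimension $q^{3n-2}$ for $\Gamma(T^n)$. For $n=1$ this space already lies in $\St\otimes C$. When $k=4$ it is the $q$-dimensional eigenspace with eigenvalue $2-P$ computed in \cite{LM08}.

\medskip
\noindent\textbf{(ii)} Suppose also that $q=p$. We compute the first coordinate of the point of $Z$ attached to $\bc_j$. The vector $w_0=\bc_j(\epsilon_0)$ has weight zero in $W_k$. The construction of $\psi$ in Lemma \ref{generic} applies directly, with $t=1$ and the topology of $K_\infty$. Expand the coordinates of $g\mapsto g^\dagger w_0$ in powers of $1/\theta$. The coefficients lie in $\cR'$, because $j<p$. By Lemma \ref{baby} they are matrix coefficients of $\nabla$, as polynomials on $\mathbf I$. Hence $\psi$ commutes with the Lie algebra $\mathfrak i^\dagger$. Since $s_1v=(2e_{-1}f_0-h_{-1})v$, we find
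\[
\psi(s_1v)=\theta^{-1}(2ef-h)w_0=\frac{2j(j+1)}{\theta}\,w_0.
\]
These scalars are distinct for $0\le j\le(p-3)/2$. So the newforms of weights $2,4,\dots,p-1$ all generate the same representation $\St\otimes C$, while their Hecke eigenspaces $\pi(\cL_j)$ are pairwise nonisomorphic.

\end{document}
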